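\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\E{\mathcal{E}}
\def\D{\mathcal{D}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\sc Hearing integrability: local spectral rigidity of integrable Hamiltonians and of coupled angular momenta}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inverse spectral theorems for toric and semitoric systems use the joint spectrum of commuting operators, and they compare systems that are both assumed to be integrable. We prove a local theorem which uses the spectrum of one operator and assumes integrability on one side only. Let $P$ be an integrable Berezin--Toeplitz operator with two degrees of freedom, whose principal symbol $H$ is a nondegenerate function of action variables. If another Berezin--Toeplitz operator has the same eigenvalues and its principal symbol $H'$ is $C^\ell$-close to $H$, then $H'$ is conjugate to $H$ by a Hamiltonian diffeomorphism. In particular $H'$ is completely integrable. The theorem can be localized in energy. We apply it to two coupled angular momenta, one much larger than the other, including in the semitoric regime away from the focus-focus energy.
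\end{abstract}

\section{Introduction}

\subsection{A basic question in spectroscopy: can one hear integrability?}

In the model of Sadovski\'i and Zhilinski\'i \cite{SZ}, two angular momenta of lengths $R_1<R_2$ and directions $n_i=(x_i,y_i,z_i)\in\mathbb S^2$ have energy $H$ and a conserved quantity $J$ given by
\begin{equation}\label{eq:model}
H=(1-t)z_1+t\,n_1\cdot n_2,\qquad J=R_1z_1+R_2z_2,\qquad t\in[0,1].
\end{equation}
Le Floch and Pelayo \cite{LFP} proved that this system is of toric type or semitoric, except for two values of $t$. For half-integers $R_1,R_2$ they quantized it by commuting operators $\hat J_k,\hat H_k$, and they studied how its symplectic invariants appear in the joint spectrum. Their work belongs to a programme whose aim is to recover a classical integrable system from its quantum spectrum.

That programme takes for granted that the unknown system is integrable, and that the eigenvalues of a second commuting operator are available. A list of energy levels comes with neither piece of information. Suppose that a Hamiltonian has the same levels as an integrable one. Must it be integrable, and must it be the same system? We show that the answer is yes in a neighborhood of a nondegenerate integrable Hamiltonian.

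\subsection{Past works}

The inverse spectral conjecture \cite[Conjecture 9.1]{PV} was proved for toric systems by Charles, Pelayo and V\~u Ng\d{o}c \cite{CPV}, and for simple semitoric systems by Le Floch and V\~u Ng\d{o}c \cite{LV}. See also \cite{DHV} on the rotation number and \cite{PPT} on non-simple systems. These works concern joint spectra of integrable systems.

For a single operator, Zelditch \cite{Ze} determined generic analytic simple surfaces of revolution within that class. The Birkhoff normal form at a nonresonant minimum is a spectral invariant \cite{GPU}, but it only sees a Taylor series. Isospectral deformations were studied near KAM tori by Popov and Topalov \cite{PT}, and for Liouville metrics by Henheik, Kaloshin, Li and Vig \cite{HKLV}.

The closest result is the theorem of Hezari and Zelditch \cite{HZ} that nearly circular ellipses are spectrally determined among all smooth domains. They show that isospectrality preserves certain families of periodic orbits, and then apply a theorem of Avila, De Simoi and Kaloshin \cite{ADK} which is specific to ellipses. We follow the first half of this plan and replace the second half by a general construction.

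Several other ideas are borrowed. The contribution of periodic tori to traces is due to Berry and Tabor \cite{BT}. The passage from a spectrum to a cohomological equation, through periodic orbits, goes back to Guillemin and Kazhdan \cite{GK}. De la Llave \cite{dlL} proved a converse to Poincar\'e's periodic orbit obstructions to the integrability of families. Our iteration is of Moser's type \cite{Mo}.

\subsection{Main results}

\subsubsection{Spectral rigidity of integrable Hamiltonians}

Let $(M,\omega)$ be a compact connected K\"ahler manifold of real dimension four, $L$ a prequantum line bundle and $K$ a Hermitian holomorphic line bundle. Berezin--Toeplitz operators are sequences $P=(P_k)$ acting on $H^0(M,L^k\otimes K)$, as in \cite[Section 4.1]{LFP}. We put $\T^2=\R^2/2\pi\Z^2$ and fix an open interval $\E\subset\R$, possibly $\R$ itself.

\begin{dfn}\label{def:nd}
A function $H\in C^\infty(M)$ is \emph{of toric type over $\E$} if $W=H^{-1}(\E)$ carries a Hamiltonian $\T^2$-action with the following properties. The action is free on a dense subset, its orbits are the fibers of its momentum map $\mu$, and $H=h\circ\mu$ with $h$ smooth near $\Delta=\mu(W)$. Write
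\[
\nu=\nabla h,\qquad B=\nabla^2h,\qquad \D=(B^{-1}\nu)\cdot\nabla .
\]
We call $H$ \emph{nondegenerate} if:
\begin{enumerate}
\item[(N1)] $\det B\neq0$ on $\Delta$, and every critical point of $H$ in $W$ is fixed by $\T^2$;
\item[(N2)] $\D$ is transverse to every edge of $\Delta$, including at the vertices;
\item[(N3)] at each vertex, the components of $\nu$ are rationally independent;
\item[(N4)] for some $q$, the map $(h,\D h,\dots,\D^qh):\Delta\to\R^{q+1}$ is an injective immersion.
\end{enumerate}
\end{dfn}

The vector field $\D$ is characterized by $\D\nu=\nu$, so the rotation number is constant along it. Condition (N1) contains Kolmogorov's twist condition. Condition (N2) says that the rotation number varies along each family of elliptic periodic orbits. Condition (N4) prevents two families of tori from having the same relation between energy and period.

\begin{dfn}
A self-adjoint Berezin--Toeplitz operator $P$ is \emph{integrable over $\E$} if its principal symbol is of toric type over $\E$, and if it commutes with a family of Berezin--Toeplitz operators whose principal symbols are real, are invariant on $W$, and have Hamiltonian vector fields spanning the tangent space of every orbit in $W$. The family may include $P$.

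Two operators are \emph{isospectral in $\E$} if their eigenvalues can be matched, with multiplicities, up to a uniform error $o(k^{-2})$. Eigenvalues outside $\E$ may be left unmatched.
\end{dfn}

\begin{thm}\label{thm:main}
Let $P$ be integrable over $\E$, with nondegenerate principal symbol $H$, and let $\E'\subset\E$ be a compact interval. There are $\ell\in\mathbb N$ and $\eps_0>0$ with the following property. Let $P'$ be any self-adjoint Berezin--Toeplitz operator which is isospectral to $P$ in $\E$ and whose principal symbol satisfies $\|H'-H\|_{C^\ell}\le\eps_0$. Then there is a smooth Hamiltonian diffeomorphism $\Phi$ of $M$ which maps $H^{-1}(\E')$ onto $H'^{-1}(\E')$ and satisfies
\[
H'\circ\Phi=H\quad\text{on }H^{-1}(\E').
\]
In particular $H'$ is completely integrable on $H'^{-1}(\E')$. If $\E=\R$, the conjugacy holds on all of $M$.
\end{thm}

Nothing is assumed about the dynamics of $H'$, the lower order symbols of $P'$, or operators commuting with $P'$. The conclusion is optimal: by Egorov's theorem, every Hamiltonian conjugate of $H$ is the principal symbol of an operator with exactly the spectrum of $P$.

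The obstacle in the proof is that $H'$ could a priori be chaotic, with long periodic orbits about which nothing is known. We therefore alternate between the spectrum and the dynamics. If $H'$ is $\eps$-close to $H$, traces can be analyzed up to a time $\eps^{-c}$. They show that a change of variables reduces the distance to $\eps^{1+c'}$. This gives access to longer times, and we repeat.

\subsubsection{Spectral rigidity of coupled angular momenta}

\begin{thm}\label{thm:cam}
The operator $\hat H_k$ of \cite{LFP} satisfies the hypotheses of Theorem \ref{thm:main} in the following cases.
\begin{enumerate}
\item Fix a compact interval in $(0,1)\setminus\{\frac12\}$. If $R_2/R_1$ is large enough, the hypotheses hold with $\E=\R$ for all but countably many $t$ in this interval.
\item Let $t=\frac12$, so that the system is semitoric with a focus-focus point at energy $0$. Fix an interval $\E$ with closure in $(-1,0)\cup(0,1)$. The hypotheses hold if $R_2/R_1$ is large enough.
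\end{enumerate}
\end{thm}

In the first case, the energy levels alone determine $H$ up to conjugacy among all nearby smooth functions on $\mathbb S^2\times\mathbb S^2$.

\begin{rmk}
Theorem \ref{thm:main} is local, and we prove nothing about Hamiltonians far from $H$. It does not cover energy levels which contain a focus-focus or hyperbolic singularity. The lower bound on $R_2/R_1$ in Theorem \ref{thm:cam} is not made explicit.
\end{rmk}

\subsection{Structure of the article}

Section \ref{s:cl} studies the resonances of $H$. Section \ref{s:qu} derives an estimate on $H'-H$ from the spectrum. Section \ref{s:it} iterates this estimate and proves Theorem \ref{thm:main}. Section \ref{s:cam} proves Theorem \ref{thm:cam}. Two technical proofs are given in the appendix.

\section{Classical properties of $H$}\label{s:cl}

\subsection{Notation}

Until the end of Section \ref{s:it} we work under the hypotheses of Theorem \ref{thm:main}. Choose a compact interval $\E_0$ containing $\E'$ in its interior, and a small $s_0>0$, such that the sets
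\[
W^s=\{x\in M:\dist(H(x),\E_0)\le s\},\qquad 0\le s\le s_0,
\]
lie in $W$, and the closure of $W^{s_0}\setminus W^0$ contains no critical point of $H$. If $\E=\R$ we take $W^s=M$. The gradient flow of $H$ identifies these sets. Hence interpolation inequalities on $W^s$, and extension operators from $W^s$ to $M$ bounded in every $C^r$, have constants independent of $s$. Unless stated otherwise, constants depend only on $H$, on these choices, and on their subscripts.

Let $V$ be the finite set of fixed points in $W^{s_0}$ and put $d_V=\min(1,\dist(\cdot,V))$. Near any orbit the action is equivalent to the standard one on $T^*\T^2$, $\C\times T^*\mathbb S^1$ or $\C^2$. By (N1) and (N3), $\nu$ does not vanish, and the derivative of $h$ along an edge does not vanish. Fix a compact neighborhood $D\subset\R^2$ of $\mu(W^{s_0})$ near which $\nu\ne0$, $\det B\neq0$ and (N4) holds.

The flow of $H$ is $\phi_\tau(x)=\exp(\tau\nu(\mu(x)))\cdot x$, so its derivatives grow polynomially in $\tau$. For $m\in\Z^2$, let $\hat f_m$ be the component of weight $m$ of a function $f$ under the action. Then
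\[
X_H\hat f_m=i\,d_m\hat f_m,\qquad d_m=m\cdot\nu\circ\mu .
\]
We have $\|\hat f_m\|_{C^r}\le C_r\|f\|_{C^r}$, and $\|\hat f_m\|_{C^0}\le C_r|m|^{-r}\|f\|_{C^r}$ for $m\ne0$. Put $Z_m=\{d_m=0\}$.

\subsection{Resonant hypersurfaces}

\begin{lm}\label{lm:transv}
For $m\neq0$ put $d=d_m/|m|$. At every point of $W^{s_0}$ where $|d|\le c$, we have $|\nabla d|\ge c\,d_V$.
\end{lm}

\begin{proof}
Let $e$ be a unit vector. At a zero of $e\cdot\nu$, its gradient $Be$ is nonzero and $\D(e\cdot\nu)=0$. By (N2), its derivative along any edge through that point is nonzero. Thus a zero of $e\cdot\nu\circ\mu$ is a regular point unless it lies in $V$. In that case the quadratic part is $a_1|z_1|^2+a_2|z_2|^2$ with $a_1a_2\neq0$. The lemma follows by compactness in $e$.
\end{proof}

The next lemma divides by $d_m$ with a fixed loss of derivatives. It is proved in the appendix.

\begin{lm}\label{lm:div}
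Let $m\neq0$ and let $g\in C^\infty(W^s)$ have weight $m$. There is $u\in C^\infty(W^{3s/4})$ of weight $m$ such that, for every $r$,
\[
\sup_{W^{3s/4}}|g-d_mu|\le\sup_{Z_m\cap W^{7s/8}}|g|,\qquad \|u\|_{C^r}\le C_r\,s^{-r-2}\|g\|_{C^{r+3}} .
\]
\end{lm}

\begin{lm}\label{lm:sample}
Let $Q$ be large in terms of $\ell$, and let $Q^{-1/4}\le s\le s_0$. Let $X$ be the set of points of $W^{7s/8}$ which lie on some $Z_m$ with $0<|m|\le Q$ and satisfy $d_V\ge Q^{-1/2}$. Then for every smooth $g$,
\[
\sup_{W^{3s/4}}|g|\le C_\ell\Big(\sup_X|g|+Q^{-\ell/2}\|g\|_{C^\ell(W^s)}\Big).
\]
\end{lm}

\begin{proof}
By Lemma \ref{lm:transv}, the polar angle of $\nu\circ\mu$ has gradient at least $c\,d_V$. The directions of the vectors $m$ with $|m|\le Q$ are $C/Q$-dense. For a large constant $C'$, start at a point of $W^{13s/16}$ where $d_V\ge2C'Q^{-1/2}$ and follow this gradient for a length $C'Q^{-1/2}$. The path meets $X$. So every point of $W^{13s/16}$ is within $O(Q^{-1/2})$ of $X$.

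A polynomial of degree less than $\ell$ on a ball is bounded by twice its maximum on a fine enough net. Apply this to the Taylor polynomial of $g$ on a ball of radius $C_\ell Q^{-1/2}$.
\end{proof}

\subsection{Isolated periodic tori}

We call $I\in D$ \emph{$\tau$-periodic} if $\tau\nu(I)\in2\pi\Z^2$.

\begin{lm}\label{lm:iso}
There is $C_1$ such that the following holds for small $\eta$, with $\lambda=\eta^{4q+4}$. Let $0<|m|\le\eta^{-1/2}$ and let $x\in Z_m\cap W^{7s_0/8}$ satisfy $d_V(x)\ge C_1\sqrt\eta$. For all $\tau$ in a subset of $[c,\eta^{-1}]$ of positive measure, there is a $\tau$-periodic point $I_*\in\Delta$ such that:
\begin{enumerate}
\item $m\cdot\nu(I_*)=0$ and $|I_*-\mu(x)|\le C\eta$;
\item $I_*$ is at distance at least $c\eta$ from the edges;
\item $|h(I)-h(I_*)|>\lambda$ whenever $I$ belongs to $\mu(V)$ or is another $\tau$-periodic point of $D$.
\end{enumerate}
\end{lm}

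\begin{proof}
The point $I_0=\mu(x)$ is $\tau_0$-periodic for $\tau_0=2\pi|m|/|\nu(I_0)|$. Let $I(\sigma)$ be the integral curve of $\D$ through $I_0$. Since $\nu(I(\sigma))=e^\sigma\nu(I_0)$, the point $I(\sigma)$ is $\tau_0e^{-\sigma}$-periodic, and it satisfies (1) for $|\sigma|\le\eta$. If $C_1$ is large, at most one edge comes within $C\eta$ of $I_0$. By (N2), property (2) then holds for all $\sigma$ in one of the two intervals $\pm[\eta/2,\eta]$.

Any other $\tau_0e^{-\sigma}$-periodic point has the form $I'(\sigma)$, where $I'$ is the integral curve through another $\tau_0$-periodic point $I_0'$ near $D$. Since $\nu$ is a local diffeomorphism, these points are $c/\tau_0$-separated. So there are $O(\eta^{-2})$ of them, and $b=|I_0'-I_0|\ge\eta$.

Put $g(\sigma)=h(I'(\sigma))-h(I(\sigma))$. Then $|g^{(j)}|\le Cb$ for $j\le q+1$, and (N4) gives $\max_{j\le q}|g^{(j)}|\ge cb$ at every point. Split the range of $\sigma$ into boundedly many intervals on which one derivative stays large. The standard sublevel set estimate shows that $\{|g|\le\lambda\}$ has measure at most $C(\lambda/b)^{1/q}$.

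By (N4) and $\D\ne0$, the functions $\D h,\dots,\D^{q+1}h$ have no common zero. So for each vertex $v$, the set where $|h(I(\sigma))-h(v)|\le\lambda$ has measure at most $C\lambda^{1/(q+1)}$. In total, (3) fails on a set of measure $O(\eta^2)<\eta/2$.
\end{proof}

\section{Periodic tori from the spectrum}\label{s:qu}

\subsection{Propagators of Berezin--Toeplitz operators}

We use the following standard facts \cite{Ch1,Ch2,CL}. Let $P'$ be self-adjoint with principal symbol $H'$ and Hamiltonian flow $\phi'_\tau$. For $\chi\in C_c^\infty(\R)$, the operator $\chi(P')$ is a Berezin--Toeplitz operator with principal symbol $\chi(H')$ and microsupport in $H'^{-1}(\operatorname{supp}\chi)$. By Egorov's theorem, if $\Phi$ is a Hamiltonian diffeomorphism, then $P'$ is unitarily equivalent to a Berezin--Toeplitz operator with principal symbol $H'\circ\Phi$.

\begin{prop}\label{prop:kernel}
Let $R$ be a Berezin--Toeplitz operator with principal symbol $r$, and fix $\tau$. Let $u_k(x)$ be the value at $(x,x)$ of the Schwartz kernel of $R_ke^{-ik\tau P'_k}$.
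\begin{enumerate}
\item With constants depending on all the data,
\[
|u_k(x)|\le Ck^2e^{-ck\dist(x,\phi'_\tau x)^2}+O(k^{-\infty}).
\]
Moreover $u_k=O(k^{-\infty})$ on compact sets disjoint from the microsupport of $R$.
\item If $\phi'_\tau(x)=x$, then in Darboux coordinates centered at $x$, for every $v\in\R^4$,
\[
(2\pi/k)^2e^{-ikA(x)}\,u_k(x+v/\sqrt k)\longrightarrow r(x)\,\langle\mathsf Me_v,e_v\rangle .
\]
Here $e^{iA(x)}$ is $e^{-i\tau H'(x)}$ times the holonomy of $L$ along the closed orbit. The unitary operator $\mathsf M$ on $L^2(\R^2)$ does not depend on $R$, and up to a phase it is the metaplectic operator of $d\phi'_\tau(x)$. The state $e_v$ is the phase space translate by $v$ of a normalized Gaussian $e_0$.
\end{enumerate}
\end{prop}

This is the restriction to the diagonal of the description of the propagator as a Lagrangian state \cite{CL}; see \cite{Pa} for scaling asymptotics of this kind. Indeed, the kernel is $(k/2\pi)^2F^k(a+O(k^{-1}))+O(k^{-\infty})$, where $|F|$ has a transversally nondegenerate maximum, equal to $1$, along the graph of $\phi'_\tau$. On the graph, $F$ is the prequantum lift of the flow and $\nabla F=0$. The second derivatives of $F$ and the modulus of $a$ there are those of the linear model \cite{Ch2,CL}. No hypothesis on the fixed point set is involved.

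\subsection{The resonant part of an isospectral perturbation}

\begin{prop}\label{prop:key}
There are $a\in(0,\frac1{10})$ and $c_*>0$ such that the following holds for small $\eps$, with $\eta=\eps^a$ and $\sqrt\eta\le s\le s_0$. Suppose that $H'=H+f$ is the principal symbol of a self-adjoint operator $P'$ isospectral to $P$ in $\E$, and that
\[
\|f\|_{C^1(M)}\le c_*,\qquad \|f\|_{C^2(W^s)}\le\eps .
\]
If $0<|m|\le\eta^{-1/2}$ and $x\in Z_m\cap W^{7s/8}$, then
\[
|\hat f_m(x)|\le C\eps^{1+a/2}.
\]
If moreover $d_V(x)\ge C_1\sqrt\eta$, the same bound holds for $\hat f_0(x)$.
\end{prop}

\begin{proof}
The function $\hat f_m$ vanishes on $V$ and is $C\eps$-Lipschitz. So we may assume $d_V(x)\ge C_1\sqrt\eta$. Take $\tau$ and $I_*$ from Lemma \ref{lm:iso}, and put $E=h(I_*)$ and $\Lambda=\mu^{-1}(I_*)$. Since $x$ is within $C\sqrt\eta$ of $\Lambda$, it suffices to show that
\begin{equation}\label{eq:goal}
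|\hat f_m|+|\hat f_0|\le C\eps^{4/3}\quad\text{on }\Lambda .
\end{equation}
Below, $N$ stands for integers depending only on $q$. We choose $a$ so small that each of the finitely many factors $\eta^{-N}$ which occur, including powers of $\lambda^{-1}$, is at most $\eps^{-1/10}$.

Choose $\chi$ supported in $(E-\lambda/4,E+\lambda/4)$ and equal to $1$ on $[E-\lambda/8,E+\lambda/8]$. Each operator has $O(k^2)$ eigenvalues, so isospectrality gives
\begin{equation}\label{eq:traces}
\tr\chi(P'_k)e^{-ik\tau P'_k}=\tr\chi(P_k)e^{-ik\tau P_k}+o(k).
\end{equation}
We compute both sides. Steps 1--3 apply to $P'$, and also to $P$ with $f=0$.

\paragraph{Step 1: the perturbed flow.}
For small $c_*$, the function $H'$ increases along the gradient lines of $H$ in $W^{s_0}\setminus W^0$. Hence
\begin{equation}\label{eq:margin}
\dist(H',\E_0)\ge 15s/16\quad\text{outside }W^s .
\end{equation}
So the orbits of $H'$ with energy $E+O(\lambda)$ stay in $W^s$. The map $\phi_{-\sigma}\circ\phi'_\sigma$ is the flow of the time-dependent Hamiltonian $f\circ\phi_\sigma$, whose $C^2$ norm is $O(\eta^{-2}\eps)$ for $0\le\sigma\le\tau$. By Gronwall's lemma, $\phi'_\sigma$ and $\phi_\sigma$ are $O(\eta^{-N}\eps)$-close in $C^1$ at these energies.

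\paragraph{Step 2: fixed points away from $\Lambda$.}
Let $U=\{|\mu-I_*|<\lambda\}$. Let $y\notin U$ be a fixed point of $\phi'_\tau$ with $|H'(y)-E|\le\lambda/4$. We claim that
\begin{equation}\label{eq:nonres}
\dist\big(\tau\nu(\mu(y)),2\pi\Z^2\big)\ge c\lambda .
\end{equation}
Otherwise there would be a $\tau$-periodic point close to $\mu(y)$, different from $I_*$ and with energy within $\lambda$ of $E$. This contradicts Lemma \ref{lm:iso}. That lemma also shows that $\mu(y)$ is at distance at least $c\lambda$ from the vertices.

In the local models, an element $\alpha\in\T^2$ moves $y$ by at least $c\dist(\alpha,0)$ times the distance from $y$ to the non-free orbits. By Step 1, $\phi_\tau$ moves $y$ by $O(\eps^{9/10})$. So \eqref{eq:nonres} places $y$ within $\eps^{1/2}$ of a one-dimensional orbit.

There we have coordinates $(z,\vartheta,I_2)\in\C\times T^*\mathbb S^1$, with distortion $O(\eta^{-N})$, in which
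\[
\phi_\tau(z,\vartheta,I_2)=(e^{i\tau\nu_1}z,\ \vartheta+\tau\nu_2,\ I_2),\qquad |\nu_2|\ge c.
\]
At $y$, the number $\tau\nu_2$ is within $O(\eps^{9/10})$ of $2\pi\Z$. Hence $|e^{i\tau\nu_1}-1|\ge c\lambda$ by \eqref{eq:nonres}. Let $\Psi(\tau,\cdot)$, with values in $\C\times\mathbb S^1$, be the change of $(z,\vartheta)$ under $\phi'_\tau$. Its Jacobian with respect to $(z,\tau)$ at $(\tau,y)$ is
\[
|e^{i\tau\nu_1}-1|^2\,\nu_2+O(\eta^{-N}\eps^{1/2})\neq0 .
\]

The zeros of $\Psi$ at which it is a submersion form a surface. Apply Sard's theorem to the projection of this surface to the $\tau$-axis. For almost every $\tau$, the map $\Psi(\tau,\cdot)$ has rank three at all these zeros. We choose $\tau$ with this property for both $H'$ and $H$, as Lemma \ref{lm:iso} allows. By Proposition \ref{prop:kernel}(1) and compactness, $M\setminus U$ then contributes $O(k^2k^{-3/2})=o(k)$ to each trace.

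\paragraph{Step 3: the contribution of $U$.}
Use action-angle coordinates $(\theta,I)$ near $\Lambda$. By Lemma \ref{lm:iso}(2), their distortion is $O(\eta^{-N})$. The map $\phi'_\tau$ sends $(\theta,I)$ to a point $(\theta',I')$ with
\[
\theta'=\theta+\tau\nu(I)+O(\eta^{-N}\eps)\quad\text{in }C^1 .
\]
Since $B$ is invertible, for each $\theta$ there is a unique $I(\theta)$ with $(\theta,I(\theta))\in U$ and $\theta'=\theta$ in $\T^2$. It satisfies $I(\theta)=I_*+O(\eta^{-N}\eps)$, and $\dist(\theta',\theta)\ge c|I-I(\theta)|$ on $U$.

Let $S\subset\T^2$ be the set of $\theta$ for which $(\theta,I(\theta))$ is a fixed point. Integrate the kernel first in $I$. By Proposition \ref{prop:kernel}, the result is uniformly $O(k)$, and it is $o(k)$ for $\theta\notin S$. For $\theta\in S$, substitute $I=I(\theta)+p/\sqrt k$. Dominated convergence gives
\begin{equation}\label{eq:trace}
k^{-1}\tr\chi(P'_k)e^{-ik\tau P'_k}=\int_Se^{ikA(\theta)}b(\theta)\,d\theta+o(1),
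\end{equation}
where
\[
b(\theta)=\frac1{(2\pi)^2}\int_{\R^2}\langle\mathsf Me_{(0,p)},e_{(0,p)}\rangle\,dp=\int_{\R^2}\mathsf M(w,w)\,|e_0(w)|^2\,dw .
\]
The second equality is Fourier inversion, since $e_{(0,p)}(w)=e^{ip\cdot w}e_0(w)$.

Up to a constant phase, the kernel of $\mathsf M$ is $(2\pi)^{-1}|\det\partial\theta'/\partial I|^{-1/2}e^{i\Sigma(w,w')}$, where $\Sigma$ is the quadratic generating function of $d\phi'_\tau$. Therefore
\begin{equation}\label{eq:amp}
|b(\theta)|\le b_*\big(1+O(\eps^{9/10})\big),\qquad b_*=\frac1{2\pi}|\det\tau B(I_*)|^{-1/2}.
\end{equation}

\paragraph{Step 4: the integrable trace.}
For $P$ we have $S=\T^2$, and $A$ is a constant $A_*$. The linearized flow is a shear, so $\Sigma(w,w)=0$, and the amplitude, which we call $b_P$, has modulus exactly $b_*$. We show that its phase is constant as well.

Let $T$ be one of the operators commuting with $P$, and let $X$ be the Hamiltonian vector field of its principal symbol. Let $R$ be microsupported in $U$, with principal symbol $r$. The trace of $ik[T_k,R_k]e^{-ik\tau P_k}$ vanishes, and $ik[T,R]$ has principal symbol $\pm Xr$. The computation of Step 3 gives
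\[
\int_\Lambda(Xr)\,b_P\,d\theta=0
\]
for every $r$. The fields $X$ are constant on $\Lambda$ and span its tangent space, so $b_P$ is constant almost everywhere. Thus, for some $\zeta$ of modulus one,
\begin{equation}\label{eq:ref}
k^{-1}\tr\chi(P_k)e^{-ik\tau P_k}=(2\pi)^2\zeta\,b_*e^{ikA_*}+o(1).
\end{equation}

\paragraph{Step 5: comparison.}
Combine \eqref{eq:traces}, \eqref{eq:trace} and \eqref{eq:ref}, multiply by $e^{-ikA_*}$, and take Ces\`aro means in $k$. This gives
\[
\int_{S_*}b\,d\theta=(2\pi)^2\zeta\,b_*,\qquad S_*=\{\theta\in S:e^{iA(\theta)}=e^{iA_*}\}.
\]
By \eqref{eq:amp}, the complement of $S_*$ in $\T^2$ has measure $O(\eps^{9/10})$. In other words, nearly all the closed orbits of $\Lambda$ survive with the same action.

Let $\langle f\rangle(\theta)$ be the average of $f$ over the orbit of $H$ through $(\theta,I_*)$. For $\theta\in S$, the closed orbit $(\theta(\sigma),I(\sigma))$ of $H'$ stays within $O(\eta^{-N}\eps)$ of that orbit, and $\dot\theta=\nu(I_*)+O(\eta^{-N}\eps)$. By Stokes' formula, modulo $2\pi$ and up to an overall sign,
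\[
A(\theta)-A_*=\int_0^\tau\Big((I-I_*)\cdot\dot\theta-\big(h(I)-h(I_*)\big)-f\Big)d\sigma=-\tau\langle f\rangle(\theta)+O(\eta^{-N}\eps^2).
\]
The right-hand side has modulus less than $\pi$. Hence $\langle f\rangle=O(\eps^{19/10})$ on $S_*$.

Every point of $\T^2$ is within $O(\eps^{9/20})$ of $S_*$, and $\langle f\rangle$ is $C\eps$-Lipschitz. So $|\langle f\rangle|\le C\eps^{4/3}$ everywhere. Since $m\cdot\nu(I_*)=0$, the restrictions of $\hat f_m$ and $\hat f_0$ to $\Lambda$ are Fourier components of $\langle f\rangle$. This proves \eqref{eq:goal}.
\end{proof}

\section{Construction of the conjugacy}\label{s:it}

We use the usual smoothing, interpolation and composition estimates \cite{Ha}. We write $\|\cdot\|_r$ for the $C^r$ norm on the set under consideration. With $a$ as in Proposition \ref{prop:key}, put $\gamma=a/8$ and $\beta=a/64$.

\subsection{One step}

\begin{lm}\label{lm:step}
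Let $\ell\ge4$, let $\eps$ be small in terms of $\ell$, put $Q=\eps^{-\beta}$, and let $Q^{-1/(\ell+4)}\le s\le s_0$. Let $f$ be as in Proposition \ref{prop:key}. There is a real $G\in C^\infty(M)$, with time-one map $\phi^G$, such that $f^+=(H+f)\circ\phi^G-H$ satisfies, for every $r\geq1$,
\begin{align}
\|G\|_{r+1}&\le C_rs^{-r-3}Q^6\|f\|_r,\label{eq:G}\\
1+\|f^+\|_r&\le C_rs^{-r-3}Q^6(1+\|f\|_r),\label{eq:high}\\
\|f^+\|_0&\le C_\ell\big(Q^2\eps^{1+a/2}+Q^{14}\e^{\,}_{}\eps^2+Q^{2-\ell/2}\|f\|_\ell\big).\label{eq:low}
\end{align}
The norms of $f$ are taken on $W^s$, and those of $f^+$ on $W^{s/2}$.
\end{lm}

\begin{proof}
Extend $f|_{W^s}$ to $M$ and smooth it at scale $1/Q$. This gives $g$ with
\[
\|g\|_{r+4}\le C_rQ^4\|f\|_r,\qquad \|f-g\|_0\le C_\ell Q^{-\ell}\|f\|_\ell .
\]
For $0<|m|\le Q$, let $u_m$ be the function associated with $\hat g_m$ by Lemma \ref{lm:div}. Put $G=\operatorname{Re}\sum(-i)u_m$ on $W^{3s/4}$ and extend it to $M$. Then \eqref{eq:G} holds, and in particular $\|G\|_2\le Q^7\eps$. So $\phi^G$ maps $W^{s/2}$ into $W^{3s/4}$, and the composition estimates give \eqref{eq:high}.

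On $W^{3s/4}$ we have $X_HG=\operatorname{Re}\sum d_mu_m$. Therefore $f-X_HG$ is the real part of
\[
\hat f_0+\sum_{|m|>Q}\hat f_m+\sum_{0<|m|\le Q}(\hat f_m-\hat g_m)+\sum_{0<|m|\le Q}(\hat g_m-d_mu_m).
\]
By Proposition \ref{prop:key} and Lemma \ref{lm:sample}, the first term is $O(\eps^{1+a/2}+Q^{-\ell/2}\|f\|_\ell)$. The next two are $O(Q^{2-\ell}\|f\|_\ell)$. By Proposition \ref{prop:key} and Lemma \ref{lm:div}, the last is $O(Q^2\eps^{1+a/2}+Q^{2-\ell}\|f\|_\ell)$. Finally, Taylor's formula along the flow of $G$ gives
\[
f^+=f-X_HG+O(\|G\|_2^2+\eps\|G\|_1)\quad\text{on }W^{s/2},
\]
which proves \eqref{eq:low}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $\eps_{j+1}=\eps_j^{1+\gamma}$, $Q_j=\eps_j^{-\beta}$ and $s_j=2^{-j}s_0$. We will fix $\ell$ large and then $\eps_0$ small, so that $s_j\ge Q_j^{-1/(\ell+4)}$ for all $j$. Starting from $\Phi_0=\mathrm{id}$, we construct Hamiltonian diffeomorphisms $\Phi_{j+1}=\Phi_j\circ\phi^{G_j}$ such that $f_j=H'\circ\Phi_j-H$ satisfies
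\begin{equation}\label{eq:ind}
\|f_j\|_2\le\eps_j,\qquad 1+\|f_j\|_\ell\le\eps_j^{-1}\qquad\text{on }W^{s_j}.
\end{equation}
This holds for $j=0$. Suppose that it holds up to $j$.

By Egorov's theorem, $H+f_j$ is the principal symbol of an operator isospectral to $P$ in $\E$. The previous steps give $\|G_i\|_2\le\eps_i^{1/2}$ for $i<j$, so $\|f_j\|_{C^1(M)}\le c_*$. Thus Lemma \ref{lm:step} applies and defines $G_j$. By \eqref{eq:high},
\[
1+\|f_{j+1}\|_\ell\le Q_j^8\eps_j^{-1}=\eps_{j+1}^{-1}.
\]
If $\beta(\ell/2-2)\ge3$, then \eqref{eq:low} gives $\|f_{j+1}\|_0\le\eps_j^{1+3\gamma}$. By interpolation,
\[
\|f_{j+1}\|_2\le C_\ell\,\eps_j^{(1+3\gamma)(1-2/\ell)-2(1+\gamma)/\ell}\le\eps_{j+1}
\]
if $\ell$ is large enough. This completes the induction.

Now fix any $r$. For large $j$, the factor $C_rs_j^{-r-3}Q_j^6$ in \eqref{eq:high} is at most $Q_j^8$. Hence $\|f_j\|_r\le C_r\eps_j^{-1}$ for all $j$. Interpolating between $C^0$ and $C^{10r}$ gives $\|f_j\|_r\le C_r\eps_j^{4/5}$, and then \eqref{eq:G} gives $\|G_j\|_r\le C_r\eps_j^{1/2}$.

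This decay is faster than any exponential. So the flows of the $-G_j$, run successively on time intervals of length $2^{-j-1}$, form a smooth Hamiltonian isotopy on $[0,1]$. Its time-one map is $\lim\Phi_j^{-1}$. Thus $\Phi=\lim\Phi_j$ is a Hamiltonian diffeomorphism, and $H'\circ\Phi=H$ on $W^0$.

As in \eqref{eq:margin}, $H'\circ\Phi$ takes no value in $\E'$ outside $W^0$. So $\Phi$ maps $H^{-1}(\E')$ onto $H'^{-1}(\E')$. There the components of $\mu\circ\Phi^{-1}$ are commuting first integrals of $H'$, independent almost everywhere.\qed

\section{Coupled angular momenta for large $R_2/R_1$}\label{s:cam}

\subsection{Action variables}

Let $H,J$ be given by \eqref{eq:model}, with $0<t<1$, and put
\[
\varrho=R_1/R_2,\qquad j=J/R_2=z_2+\varrho z_1,\qquad u=(1-t)^2+t^2+2t(1-t)j .
\]
With $e_3=(0,0,1)$, let $\mathbf b=(1-t)e_3+tn_2$. Then $H=n_1\cdot\mathbf b$ and $u=|\mathbf b|^2+O(\varrho)$.

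In case (1) of Theorem \ref{thm:cam} we work on all of $M$. In case (2) we work on $\{\pm H>E_0\}$, for a fixed $E_0>0$ such that this set contains $H^{-1}(\overline\E)$. In both cases $u$ is bounded away from zero for small $\varrho$. The critical points of $H$ are the four points $n_1,n_2\in\{\pm e_3\}$, so the working domain is connected, and in case (2) it contains exactly one of them.

We use the Lax vector of the Gaudin model \cite{BBT},
\[
\mathbf L(\zeta)=\frac{\varrho\,n_1}{\zeta}+\frac{t\,n_2}{1+t\zeta}+(1-t)e_3 .
\]
Expanding its square gives
\[
\mathbf L\cdot\mathbf L=\frac{\varrho^2}{\zeta^2}+\frac{2\varrho H}{\zeta(1+t\zeta)}+Y(\zeta),\qquad
Y(\zeta)=(1-t)^2+\frac{2t(1-t)j}{1+t\zeta}+\frac{t^2}{(1+t\zeta)^2}.
\]
On a small fixed circle $\Gamma$ around $0$, and for small $\varrho$, this is close to $Y(0)=u$. Using the principal square root, define
\[
x=\frac1{2\pi i\varrho}\oint_\Gamma\sqrt{\mathbf L\cdot\mathbf L}\;d\zeta .
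\]
This function is real-analytic in $(H,j,t,\varrho)$, including at $\varrho=0$.

\begin{lm}\label{lm:per}
For small $\varrho$, the pair $(R_1x,R_2j)$ is the momentum map of an effective $\T^2$-action.
\end{lm}

The proof is in the appendix. Put $\kappa=1-2t$, so that $Y'(0)=-t(u-\kappa)$. Expanding the square root in $\varrho$ and taking residues gives
\[
x=\frac H{\sqrt u}+\frac\varrho2\,\frac{d}{d\zeta}\Big(Y^{-1/2}-\frac{H^2Y^{-3/2}}{(1+t\zeta)^2}\Big)\Big|_{\zeta=0}+O(\varrho^2).
\]
Solving for $H$, we find $H=h(x,u)$ with
\begin{equation}\label{eq:h}
h=x\sqrt u-\frac{\varrho t}4\Big(1+x^2+\frac{\kappa(3x^2-1)}u\Big)+O(\varrho^2)
\end{equation}
in every $C^r$ norm. The fibers of the momentum map are those of $(J,H)$. They are connected, because the system is semitoric or of toric type for our parameters \cite{LFP,VN}. Hence $H$ is of toric type over $\E$. The operator $\hat H_k$ commutes with $\hat J_k$ \cite{LFP}, and $\partial_xh\neq0$, so $\hat H_k$ is integrable over $\E$.

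\subsection{Proof of Theorem \ref{thm:cam}}

Conditions (N1), (N2) and (N4) are invariant under affine changes of the actions. We check them in the coordinates $(x,u)$.

\paragraph{Conditions (N1) and (N2).}
The four critical points of $H$ are fixed by the action. At $\varrho=0$ we have $\det B=-1/(4u)$ and $\D=2(x\partial_x+u\partial_u)$. This gives (N1).

As $\varrho\to0$, the map $(x,j)$ converges in $C^1$ to $(n_1\cdot\mathbf b/|\mathbf b|,z_2)$. This limit is a submersion except over the sides of the square $[-1,1]^2$. The function $H$ is monotone along each edge of the momentum image. So an edge joins two vertices, or joins a vertex to the level $\pm E_0$, and the vertices converge to distinct corners of the square. Hence each edge converges to a nontrivial segment of a side. In the limit, $\D x\neq0$ on $x=\pm1$ and $\D u\neq0$ everywhere. So (N2) holds for small $\varrho$.

\paragraph{Condition (N3).}
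In case (2) there is no vertex over $\E$. In case (1), the frequency ratio at a vertex is
\[
\varrho\,\frac{\partial_jh}{\partial_xh}=\varrho\Big(\pm\frac{t(1-t)}{u_0}+O(\varrho)\Big),\qquad u_0\in\{1,(1-2t)^2\},
\]
and the expansion can be differentiated in $t$. For small $\varrho$, this ratio is strictly monotone on the given interval. So it is rational for only countably many $t$.

\paragraph{Condition (N4).}
In the coordinates $\nu$, the field $\D$ is the Euler vector field, and $h=(\D-1)h^*$, where $h^*$ is the Legendre transform of $h$. At $\varrho=0$ we have $x=2\nu_1\nu_2$ and $u=\nu_1^2$. So \eqref{eq:h} gives
\[
h^*=\nu_1^2\nu_2+\frac{\varrho t}4\big(1+4\nu_1^2\nu_2^2+12\kappa\nu_2^2-\kappa\nu_1^{-2}\big)+O(\varrho^2).
\]
The displayed terms are homogeneous of degrees $3,0,4,2,-2$. Therefore
\begin{align*}
\varrho^{-1}\D(\D-2)(\D-3)(\D-4)h&=180\,t\kappa/u+O(\varrho),\\
\varrho^{-1}\D(\D-3)h&=\tfrac32x^2+O(\varrho)\qquad\text{if }t=\tfrac12 .
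\end{align*}
The map $(x\sqrt u,1/u)$ is an embedding on $u>0$. The map $(x\sqrt u,x^2)$ is an embedding on $u>0$, $\pm x>0$. On compact sets, embeddings are stable under $C^1$-small perturbations. We use the first map in case (1), where $\kappa\neq0$, and the second in case (2). Thus (N4) holds with $q=4$.\qed

\appendix

\section{Appendix: proofs of technical results}

\begin{proof}[Proof of Lemma \ref{lm:div}]
Put $d=d_m/|m|$. It suffices to divide by $d$. Take a Whitney cover of $W^{3s/4}\setminus V$ by coordinate balls $B_\alpha$ with centers $x_\alpha$ and radii
\[
r_\alpha=c_0\min(s,d_V(x_\alpha)),
\]
with bounded overlap. Take a partition of unity with $|\partial^i\psi_\alpha|\le C_ir_\alpha^{-i}$. For small $c_0$, the balls $10B_\alpha$ lie in $W^{7s/8}$.

By Lemma \ref{lm:transv},
\[
n_\alpha:=|d(x_\alpha)|+r_\alpha|\nabla d(x_\alpha)|\ge c\,r_\alpha^2/c_0 .
\]
Rescale $B_\alpha$ to the unit ball. On $|y|\le10$, the function $d/n_\alpha$ is then bounded in every $C^i$. It is $O(c_0)$-close in $C^2$ to an affine function $A_0+A_1\cdot y$ with $|A_0|+|A_1|=1$.

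If $|A_0|\ge\frac34$, then $|d|\ge n_\alpha/4$ on $B_\alpha$, and we put $u_\alpha=g/d$. Otherwise, each line parallel to $A_1$ through $B_\alpha$ meets $Z_m\cap10B_\alpha$ exactly once, transversally. Let $\pi_\alpha$ be the resulting projection to $Z_m$, and put $u_\alpha=(g-g\circ\pi_\alpha)/d$. In both cases, by Hadamard's formula in the second,
\[
|g-du_\alpha|\le\sup_{Z_m\cap W^{7s/8}}|g|,\qquad
|\partial^iu_\alpha|\le C_ir_\alpha^{-2-i}\max_{l\le i+1}r_\alpha^l\sup_{10B_\alpha}|\partial^lg| .
\]
Put $u=\sum\psi_\alpha u_\alpha$. By (N3), $d\neq0$ on $V$. So $u=g/d$ in a neighborhood of $V$ which depends only on $m$, and $u$ is smooth.

Fix $r$. The balls with $r_\alpha=c_0s$ contribute at most $C_rs^{-r-2}\|g\|_{C^{r+1}}$ to the $C^r$ norm. For the other balls we use the weight of $g$. In the model $\C^2$ at a fixed point, a monomial of weight $(m_1,m_2)$ has degree at least $|m_1|+|m_2|$. So, for all but finitely many $m$, the function $g$ vanishes to order $r+3$ on $V$, and
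\[
|\partial^lg|\le C_r\,d_V^{\,r+3-l}\|g\|_{C^{r+3}}
\]
near $V$. These balls then contribute at most $C_r\|g\|_{C^{r+3}}$.

For each of the finitely many remaining $m$, we use $u=g/d$ near $V$, and $r_\alpha\ge c_ms$ elsewhere. The resulting constants are absorbed in $C_r$. Finally, replacing $u$ by its component of weight $m$ preserves both estimates.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:per}]
We use the standard factorization method \cite{BBT}. On $\Gamma$, write
\[
\mathbf M=\mathbf L/\sqrt{\mathbf L\cdot\mathbf L}=\mathbf M_++\mathbf M_-,
\]
where $\mathbf M_+$ is holomorphic inside $\Gamma$, and $\mathbf M_-$ is holomorphic outside and vanishes at infinity. By Cauchy's formula, Hamilton's equations for $R_1x$ are, up to an overall sign,
\[
\dot n_1=\mathbf M_+(0)\times n_1,\qquad \dot n_2=-\mathbf M_-(-1/t)\times n_2 .
\]
Since $\mathbf M\times\mathbf L=0$, the functions $\mathbf M_+\times\mathbf L$ and $-\mathbf M_-\times\mathbf L$ glue to a rational function. It vanishes at infinity and has the same polar parts as $\dot{\mathbf L}$. So it equals $\dot{\mathbf L}$.

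Identify vectors with elements of $\mathfrak{so}(3,\C)$ by the cross product, and solve $\dot g_\pm=\pm\mathbf M_\pm g_\pm$ with $g_\pm=1$ at time $0$. On $\Gamma$ we have $\mathbf L(\tau)=g_\pm\mathbf L(0)$. Hence
\[
\frac d{d\tau}(g_-^{-1}g_+)=\mathbf M|_{\tau=0}\;g_-^{-1}g_+,\qquad\text{so}\qquad g_-^{-1}g_+=\exp(\tau\,\mathbf M|_{\tau=0}).
\]
Since $\mathbf M\cdot\mathbf M=1$, this is the identity at $\tau=2\pi$. At that time $g_+$ and $g_-$ glue to a holomorphic function on the Riemann sphere, equal to $1$ at infinity. So $g_\pm=1$, and the flow is $2\pi$-periodic.

This flow commutes with the diagonal rotation generated by $J=R_2j$, because $x$ is a function of $H$ and $J$. As $\varrho\to0$, it converges smoothly to the rotation of $n_1$ about $\mathbf b$. The limiting $\T^2$-action has a free orbit, and so does the action for small $\varrho$.
\end{proof}

\end{document}
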